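\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Y}{\mathbf Y}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Sing}{Sing}

\title[Plateau's laws for anisotropic partitions]{Quantitative stratification and Plateau's laws for anisotropic minimal partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Plateau's laws for partitions that minimize an anisotropic surface energy whose surface tensions are $C^3$ close to a constant. No monotonicity formula is available for these energies. In $\R^3$ the interface consists of $C^{1,1/2}$ sheets. They meet in threes along $C^{1,1/2}$ curves of locally finite length, and the curves meet in fours at points whose number is locally uniformly bounded. In $\R^n$ the singular set has locally finite $(n-2)$-dimensional measure, and it is a regular triple junction outside a set of Minkowski dimension at most $n-3+\eta$. The same method shows that nearly isotropic minimizing boundaries in $\R^8$ have locally finitely many singular points.
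\end{abstract}

\maketitle

\section{Introduction}

This paper describes the singularities of partitions $\E=(E_1,\dots,E_N)$ of a domain in $\R^n$ that minimize an energy
\[
\F(\E)=\sum_{i<j}\int_{\partial^*E_i\cap\partial^*E_j}F_{ij}(\nu)\,d\Hh^{n-1}.
\]
The surface tensions $F_{ij}$ depend on the normal $\nu$, as they do for grain boundaries. We start from the quantitative stratification of Cheeger and Naber \cite{CN}, in the form that Breiner and Lamm \cite{BL} used for biharmonic maps. That method bounds the number of scales at which a solution is far from a cone, and it does so by means of a monotone quantity. We show how to run it when there is no such quantity.

For area, that is for $F_{ij}\equiv1$, the singularities are well understood. Taylor \cite{T1} proved Plateau's laws in $\R^3$: smooth sheets meet in threes along curves, and the curves meet in fours at isolated points. She also treated ellipsoidal integrands \cite{T2}. Simon \cite{Si93} proved the regularity of triple junctions in all dimensions, and Colombo, Edelen and Spolaor \cite{CES} that of tetrahedral junctions. All of these proofs use the monotonicity formula.

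Allard \cite{All} showed that this formula is essentially peculiar to area, and much less is known for other integrands. Almgren \cite{Alm} proved regularity outside a closed set of $\Hh^{n-1}$ measure zero. Junctions are understood in the plane \cite{MFG,FPS}. For two phases and an integrand close to area, Almgren, Schoen and Simon \cite{ASS} bounded the dimension of the singular set by $\max(n-8,0)+\eta$, where the required closeness depends on $\eta$; see also \cite{Fig}. The recent lectures \cite{DR} discuss the state of the subject and the lack of a stratification theory. To our knowledge it has been open whether triple junctions are regular for anisotropic tensions when $n\ge3$, and whether the singular set has dimension at most $n-2$, even for tensions arbitrarily close to a constant.

Some restriction on the tensions is needed for Plateau's laws. Let $p_1,\dots,p_4$ be the vertices of a square and let $F_{ij}\equiv|p_i-p_j|$ on the unit sphere. The paired calibrations of Lawlor and Morgan \cite{LM} show that the Voronoi partition of these points is minimizing, and it has four sheets meeting along one edge.

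We prove that Plateau's laws hold for all tensions in a $C^3$ neighborhood of a constant. Theorem \ref{volume} is a volume estimate for the quantitative strata. Theorem \ref{epsreg} shows that a minimizer which is close to a triple junction at one scale is a $C^{1,1/2}$ triple junction. From these we obtain Theorem \ref{main}: the singular set has locally finite $(n-2)$-dimensional Minkowski content, which is sharp, and it is a regular junction outside a set of dimension at most $n-3+\eta$. Theorem \ref{count} bounds the number of the remaining points when $n=3$ and shows that they are tetrahedral. It also improves the bound of \cite{ASS} in $\R^8$ from dimension $\eta$ to a bounded number of points.

Two observations replace monotonicity. First, the area density may increase slowly as the scale decreases, but it cannot cross a value that is not the density of a minimal cone. Second, once a minimizer is known to be close to a triple junction at all small scales, we measure its excess by a supremum over all smaller balls. This prevents concentration at the junction, which in \cite{Si93} is excluded by the monotonicity formula. The covering argument is that of \cite{CN,BL}. The counting argument is due to Naber, Valtorta and Veronelli \cite{NVV} and is also used in \cite{BL}. Our linearization follows \cite{Si93}, and the use of a supremum over scales is in the spirit of \cite{Si97}.

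We do not claim that the tangent cone at a tetrahedral point is unique, and for $n\ge4$ we do not remove the loss $\eta$ in the lower stratum.

\section{Background and Definitions}

Fix $n\ge3$ and $N\ge2$. All constants may depend on $n$ and $N$. A \emph{partition} $\E=(E_1,\dots,E_N)$ consists of sets of locally finite perimeter, called phases, which are disjoint and cover $\R^n$ up to null sets. On $\partial^*E_i\cap\partial^*E_j$ the normal $\nu$ points from $E_i$ to $E_j$. The tensions are positively one-homogeneous functions with $F_{ij}(\nu)=F_{ji}(-\nu)$ and
\begin{equation}\label{close}
\|F_{ij}-1\|_{C^3(\mathbb S^{n-1})}\le\ep .
\end{equation}
We write $\F(\E;U)$ for the energy in $U$, $T_r(A)$ for the $r$-neighborhood of a set $A$, and $\E_{x,r}=(\E-x)/r$.

\begin{defn}
A partition $\E$ is a \emph{$\Lambda$-minimizer} in an open set $\Omega$ if
\[
\F(\E;U)\le\F(\E';U)+\Lambda\sum_i|E_i\triangle E_i'|
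\]
whenever $U$ is open and $E_i\triangle E'_i\Subset U\Subset\Omega$ for all $i$. It is \emph{$\ep$-admissible} if \eqref{close} holds and it is an $\ep$-minimizer in $B_{1/\ep}$. It is \emph{minimal} if it is a $0$-minimizer of area in $\R^n$.
\end{defn}

Minimizing clusters with prescribed volumes are $\Lambda$-minimizers in small balls, by Almgren's volume-fixing variations \cite[Chapter 29]{Mag}. If $\E$ is a $\Lambda$-minimizer, then $\E_{x,r}$ is a $\Lambda r$-minimizer. If $\E$ is $\ep$-admissible, $|x|\le 1/(2\ep)$ and $r\le1$, then $\E_{x,r}$ is $2\ep$-admissible.

The next three lemmas are standard. The first is the elimination lemma of \cite{Wh} and \cite[Chapter 30]{Mag}.

\begin{lem}\label{density}
There are $\ep,c,C>0$ with the following property. Suppose that \eqref{close} holds, that $\E$ is a $\Lambda$-minimizer near $\overline B_r(x)$, and that $\Lambda r\le1$. Then $\F(\E;B_r(x))\le Cr^{n-1}$. Moreover, $|E_i\cap B_r(x)|\le cr^n$ implies $|E_i\cap B_{r/2}(x)|=0$.
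\end{lem}

\begin{proof}
For the first claim, fill the ball with one phase. For the second, let $v(s)=|E_i\cap B_s(x)|$ and let $P(s)$ be the perimeter of $E_i$ in $B_s(x)$. Give $E_i\cap B_s(x)$ to the phase with which it has the largest interface. For a.e.\ $s$ minimality gives
\[
\Big(\frac{1-\ep}N-2\ep\Big)P\le 2v'+2\Lambda v .
\]
The isoperimetric inequality gives $v^{(n-1)/n}\le C(P+v')$. If $\ep$ and $c$ are small, it follows that $v^{(n-1)/n}\le Cv'$, and integration proves the claim.
\end{proof}

From now on we replace each $E_i$ by the support of $\chi_{E_i}dx$. Thus the phases are closed, and each has positive lower density at each of its points. The \emph{interface} is $M=\bigcup_{i<j}E_i\cap E_j$. The set $E_i\cap E_j$ agrees with $\partial^*E_i\cap\partial^*E_j$ up to an $\Hh^{n-1}$-null set. We put
\[
\Theta(x,r)=\frac{\Hh^{n-1}(M\cap B_r(x))}{\omega_{n-1}r^{n-1}},\qquad
d(\E,\E')=\sum_{R=1}^\infty2^{-R}\min\Big\{1,\sum_i|(E_i\triangle E_i')\cap B_R|\Big\}.
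\]

\begin{lem}\label{compact}
Let $\E^m$ be $\ep_m$-admissible with $\ep_m\to0$. A subsequence converges with respect to $d$ to a minimal partition. The phases converge locally in the Hausdorff sense, and $\Theta_m(x_m,r_m)\to\Theta(x,r)$ whenever $x_m\to x$ and $r_m\to r>0$.
\end{lem}

\begin{proof}
The energy and the area agree up to a factor $1\pm\ep_m$. Hence $BV$ compactness and the usual gluing across a good sphere \cite[Chapter 21]{Mag} give minimality of the limit and weak convergence of the area measures. The limit interface is an analytic minimal hypersurface outside a null set, so it does not charge spheres. Hausdorff convergence follows from Lemma \ref{density}.
\end{proof}

In particular, if $x_m$ lies in three given phases of $\E^m$, then $\lim x_m$ lies in the same phases of the limit.

\begin{lem}\label{twophase}
In Lemma \ref{compact}, suppose that the limit consists of two half-spaces in $B_1$. Then for large $m$, in any fixed smaller ball, $M^m$ is the graph of a function that tends to zero in $C^1$ and is bounded in $C^{1,1/2}$. Suppose also that $\E^m$ is a $\Lambda$-minimizer and that $M^m\cap B_1$ lies within distance $h$ of a hyperplane with suitably oriented normal $\nu_0$. Then
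\[
\sup|\nu-\nu_0|+[\nu]_{C^{0,1/2}}\le C(h+\Lambda)\quad\text{on }M^m\cap B_{1/2}.
\]
\end{lem}

\begin{proof}
Only two phases are present in the smaller ball. Each is an almost minimizer of an elliptic integrand, and its excess tends to zero. The first claim is then the regularity theorem of \cite{DS}. If $u$ is the graph function and $\ell$ is affine, the Euler--Lagrange equation has the form
\begin{equation}\label{graph}
\Div\big(a\nabla(u-\ell)\big)=g,\qquad |g|\le C\Lambda,\qquad a=I+O(\ep+|\nabla u|+|\nabla\ell|),
\end{equation}
with $a$ bounded in $C^{0,1/2}$. The second claim follows from \cite[Theorem 8.32]{GT}.
\end{proof}

Comparison with the flow of a compactly supported vector field $X$ gives
\begin{equation}\label{first}
\Big|\sum_{i<j}\int_{E_i\cap E_j}\mathsf B_{ij}(\nu):DX\Big|\le2\Lambda\int_M|X|,\qquad \mathsf B_{ij}(\nu)=F_{ij}(\nu)I-\nu\otimes\nabla F_{ij}(\nu).
\end{equation}
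Homogeneity gives $\mathsf B_{ij}(\nu)\nu=0$.

For a minimal partition, $M$ is a stationary varifold. Thus $\Theta(x,r)$ is nondecreasing in $r$, and it is constant exactly when the partition is a cone with vertex $x$. Blow-ups and blow-downs subconverge to minimal cones. The \emph{density} of a cone with vertex $0$ is $\Theta(0,1)$. Its \emph{spine} is the largest subspace of translations that preserve it. The cone is \emph{$k$-symmetric} if its spine has dimension at least $k$. At a point $x$ outside the spine, $\Theta(x,0^+)$ is strictly less than the density, and every tangent cone has a larger spine. We use the following known facts.

\begin{enumerate}
\item[(C1)] An $(n-2)$-symmetric minimal cone is a single phase, a pair of half-spaces, or a \emph{$Y$-cone}, which consists of three wedges of angle $2\pi/3$ \cite[Chapter 30]{Mag}.
\item[(C2)] If $n=3$, the only other minimal cone is, up to rotation and relabeling, the cone over the edges of a regular tetrahedron \cite{T1}.
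\item[(C3)] If $n=8$ and $N=2$, every $1$-symmetric minimal cone is a single phase or a pair of half-spaces \cite{Sims}. Moreover, minimal cones have only finitely many densities.
\end{enumerate}
The last assertion is also used in \cite{Ed}. It holds because the links form a smoothly compact family, and by the {\L}ojasiewicz--Simon inequality \cite[Theorem 3]{Si83} all minimal links near a given one have the same area.

\begin{defn}
A partition is \emph{$(\eta,s,k)$-symmetric at $x$} if $d(\E_{x,s},\Cc)\le\eta$ for some $k$-symmetric minimal cone $\Cc$. The \emph{quantitative stratum} $\Ss^k_{\eta,r}$ is the set of $x\in B_1$ at which $\E$ is not $(\eta,s,k+1)$-symmetric for any $s\in[r,1]$.
\end{defn}

\section{Stratification Estimates}

The volume estimate of \cite{CN,BL} survives the loss of monotonicity, provided that the anisotropy is small in terms of $\eta$.

\begin{thm}\label{volume}
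For every $\eta>0$ there are $\ep,C>0$ such that every $\ep$-admissible partition satisfies
\[
\Vol\big(T_r(\Ss^k_{\eta,r})\big)\le Cr^{n-k-\eta}\qquad(0<r\le1,\ 0\le k\le n-1).
\]
\end{thm}

We first determine how much of monotonicity remains. We then count the scales at which a minimizer is far from a cone, and we finish with a covering.

\begin{lem}[Density Barrier]\label{barrier}
Let $\E^m$ be $\ep_m$-admissible with $\ep_m\to0$. Suppose that $\limsup_m\Theta_m(0,1)<b$ and that $\sup_{s\le1}\Theta_m(0,s)>b$ for all $m$. Then $b$ is the density of a minimal cone. If $0$ lies in three phases of each $\E^m$, the cone has at least three phases.
\end{lem}

\begin{proof}
Choose $t_m\le1$ such that $\Theta_m(0,t_m)>b$ and $\Theta_m(0,s)\le b$ for $2t_m\le s\le1$. Then $t_m\to0$, since otherwise a limit of $\E^m$ would violate monotonicity. A limit of $\E^m_{0,t_m}$ satisfies $\Theta(0,1)\ge b\ge\Theta(0,R)$ for all $R\ge2$. By monotonicity its blow-downs have density $b$. Every phase that contains the origin does so in both limits.
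\end{proof}

\begin{lem}[Almost Monotonicity]\label{almost}
Given $\delta,\lambda\in(0,1)$, there is $\ep>0$ such that every $\ep$-admissible partition satisfies
\begin{equation}\label{am}
\Theta(x,s)\le\Theta(x,t)+\delta\qquad(x\in B_1,\ \lambda t\le s\le t\le1).
\end{equation}
If minimal cones have only finitely many densities, then $\ep$ can be chosen so that \eqref{am} holds for all $0<s\le t\le1$.
\end{lem}

\begin{proof}
Suppose that \eqref{am} fails along a sequence with $\ep_m\to0$, and rescale so that $x=0$ and $t=1$. If $s\ge\lambda$, the limit violates monotonicity. For the second claim, pass to a subsequence with $\Theta_m(0,1)\to a$. Apply Lemma \ref{barrier} with a number $b\in(a,a+\delta)$ that is not the density of a minimal cone.
\end{proof}

Call an integer $j\ge0$ \emph{$\xi$-bad at $x$} if $\E$ is not $(\xi,2^{-j},0)$-symmetric at $x$.

\begin{lem}[Bad Scales]\label{bad}
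Given $\xi,\sigma>0$, there are $Q$ and $\ep>0$ with the following property. If $\E$ is $\ep$-admissible, $x\in B_1$ and $J\ge0$, then at most $Q+\sigma J$ integers $j\le J$ are $\xi$-bad at $x$. If minimal cones have only finitely many densities, this also holds with $\sigma=0$.
\end{lem}

\begin{proof}
For $j\ge q$ put $W_j=\Theta(x,2^{q-j})-\Theta(x,2^{-q-j})$. We claim that there are $q$ and $\ep$ such that $W_j>1/q$ for every bad $j\ge q$.

If not, there is a counterexample for each $q$, with $\ep\le1/q$ so small that \eqref{am} holds for $\delta=1/q$ and $\lambda=4^{-q}$. Then $\Theta(x,\cdot)$ oscillates by at most $3/q$ on $[2^{-q-j},2^{q-j}]$. As $q\to\infty$, the partitions $\E_{x,2^{-j}}$ subconverge to a minimal partition for which $\Theta(0,\cdot)$ is constant. This is a cone, which contradicts the badness of $j$.

Fix this $q$. After decreasing $\ep$, Lemma \ref{almost} gives $W_j\ge-\sigma/q$ for all $j\ge q$. The sum $\sum_{j=q}^JW_j$ telescopes, so it is at most $Cq$ by Lemma \ref{density}. Hence at most $Cq^2+\sigma J$ integers in $[q,J]$ are bad.

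Now suppose that there are finitely many densities, and use \eqref{am} for all $s\le t$ with $\delta=1/(2q)$. If $j\ge q$ is bad and $j'\ge j+2q$, then
\[
\Theta(x,2^{q-j'})\le\Theta(x,2^{-q-j})+\frac1{2q}\le\Theta(x,2^{q-j})-\frac1{2q}.
\]
So a sequence of bad integers with gaps at least $2q$ has at most $Cq$ terms.
\end{proof}

\begin{lem}[Cone Splitting]\label{split}
Given $\eta,\gamma>0$, there is $\xi>0$ with the following property. Suppose that $\E$ is $(\xi,s,0)$-symmetric but not $(\eta,s,k+1)$-symmetric at $x$. Then the points of $B_s(x)$ at which $\E$ is $(\xi,s,0)$-symmetric lie within distance $\gamma s$ of an affine $k$-plane.
\end{lem}

\begin{proof}
Take $x=0$ and $s=1$. If the claim fails, there are such points $y_1,\dots,y_{k+1}$, each at distance at least $\gamma$ from the span of its predecessors. Let $\xi\to0$. A limit is a minimal cone with respect to each of the vertices $0,y_1,\dots,y_{k+1}$. It is therefore $(k+1)$-symmetric, which is a contradiction.
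\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Let $\gamma=2^{-l}$, with $l$ chosen below. Take $\xi$ from Lemma \ref{split}, and apply Lemma \ref{bad} with $\sigma=\eta/(2nl)$. Fix $J$. For $I\subset\{0,\dots,J-1\}$, let $X_I$ be the set of points of $\Ss^k_{\eta,\gamma^J}$ at which $I=\{j<J: lj\text{ is }\xi\text{-bad}\}$. There are $2^J$ such sets, and $X_I$ is empty unless $\#I\le Q+\sigma lJ$.

We cover $X_I$ by balls of radius $\gamma^j$ centered in $X_I$, inductively in $j$. If $j\notin I$, Lemma \ref{split} lets us replace each ball by $C_0\gamma^{-k}$ balls of the next size. If $j\in I$, we use $C_0\gamma^{-n}$ balls. Here $C_0$ depends only on $n$. In total, $\Ss^k_{\eta,\gamma^J}$ is covered by at most
\[
C(2C_0\gamma^{-k})^J\gamma^{-n(Q+\sigma lJ)}
\]
balls of radius $\gamma^J$. Choose $l$ so that $2C_0\le\gamma^{-\eta/2}$. The number of balls is then at most $C\gamma^{-J(k+\eta)}$. Finally, $\Ss^k_{\eta,r}\subset\Ss^k_{\eta,\gamma^J}$ when $\gamma^{J+1}<r\le\gamma^J$.
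\end{proof}

\section{Regularity of Junctions}

A point of $M$ is \emph{regular} if, near it, $M$ is a $C^{1,1/2}$ hypersurface separating two phases. It is a \emph{junction point} if exactly three phases are present near it, and their three interfaces are $C^{1,1/2}$ hypersurfaces with boundary that meet transversally along their common boundary. Let $\Sing$ be the set of points of $M$ that are not regular. Let $S\subset\Sing$ be the set of those that are not junction points either. Both sets are relatively closed.

\begin{thm}\label{main}
For every $\eta\in(0,1)$ there is $\ep=\ep(n,N,\eta)>0$ with the following property. Suppose that \eqref{close} holds and that $\E$ is a $\Lambda$-minimizer in $B_2$. Then, for $0<r<1$,
\[
\Vol\big(T_r(\Sing\cap B_1)\big)\le Cr^2,\qquad \Vol\big(T_r(S\cap B_1)\big)\le Cr^{3-\eta},
\]
where $C=C(n,N,\Lambda,\eta)$. In particular $\Hh^{n-2}(\Sing\cap B_1)\le C$. At a junction point of the phases $i,j,l$, Herring's condition holds: the vector
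\[
\nabla F_{ij}(\nu_{ij})+\nabla F_{jl}(\nu_{jl})+\nabla F_{li}(\nu_{li})
\]
is tangent to the junction. Here $\nu_{ij}$ is the normal pointing from $E_i$ to $E_j$.
\end{thm}

In the lowest dimensions in which $S$ can be nonempty, we can count its points.

\begin{thm}\label{count}
Let $n=3$, or let $n=8$ and $N=2$. There is $\ep=\ep(n,N)>0$ such that, if \eqref{close} holds and $\E$ is a $\Lambda$-minimizer in $B_2$, then
\[
\#(S\cap B_1)\le C(n,N,\Lambda).
\]
If $n=3$, exactly four phases meet at each $x\in S\cap B_1$. Six sheets and four junction curves end at $x$, and they cross all small spheres about $x$ transversally, in the pattern of the edges and vertices of a tetrahedron.
\end{thm}

When $N=2$ there are no junction points, so $S$ is the whole singular set. Both theorems rest on the following result.

\begin{thm}[$\ep$-Regularity]\label{epsreg}
There are $\eta_0,\ep,c_0>0$ with the following property. If $\E$ is $\ep$-admissible and $(\eta_0,1,n-2)$-symmetric at $0$, then $S\cap B_{c_0}=\emptyset$, and $\Sing\cap B_{c_0}$ lies on a $1$-Lipschitz graph of dimension $n-2$.
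\end{thm}

\subsection{Excess decay at a triple junction}

We first assume closeness to a $Y$-cone at all scales. The next subsection shows that closeness at one scale is enough.

Let $\Y$ be the set of $Y$-cones with phases $1,2,3$. Put
\[
M_1=E_2\cap E_3,\quad M_2=E_3\cap E_1,\quad M_3=E_1\cap E_2,\quad \Gamma=E_1\cap E_2\cap E_3,
\]
and let $\rho=\dist(\cdot,\Gamma)$. Orient $M_1$ from $E_2$ to $E_3$ and write $F_1=F_{23}$, $\mathsf B_1=\mathsf B_{23}$. Do the same cyclically for $M_2$ and $M_3$.

\begin{defn}
A partition is \emph{$\delta$-trapped} if it is $\delta$-admissible, $0\in\Gamma$, and $d(\E_{p,s},\Y)\le\delta$ for all $p\in\Gamma\cap B_4$ and $0<s\le1$.
\end{defn}

If $\E$ is $\delta$-trapped with $\delta\le1/4$, then so is $\E_{p,r}$ for $p\in\Gamma\cap B_2$ and $r\le1/2$. In this subsection $\E$ is a $\delta$-trapped $\Lambda$-minimizer with $\Lambda\le\delta$, and $o(1)$ denotes quantities that tend to zero with $\delta$.

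A \emph{triod at $p$} is a triple of closed half-hyperplanes $H_1,H_2,H_3$ with a common boundary through $p$, called the axis. We impose no condition on the angles. For $p\in\Gamma$ define
\[
\beta(p,s)=\min_{\text{triods at }p}\ \max_i\ \sup_{x\in M_i\cap B_s(p)}\frac{\dist(x,H_i)}{s}.
\]
Let $Y(p,s)$ be an optimal triod, with half-hyperplanes $H_i(p,s)$ and oriented unit normals $\nu_i(p,s)$. The following hold for $p\in\Gamma\cap B_4$ and $s\le1$.

\begin{enumerate}
\item[(Y1)] We have $\beta(p,s)=o(1)$, and the angles of $Y(p,s)$ are $2\pi/3+o(1)$. Only the phases $1,2,3$ meet $B_{2s}(p)$. In this ball, outside the $o(1)s$-neighborhood of the axis, $M_i$ is a graph over $H_i(p,s)$ with gradient $o(1)$.
\item[(Y2)] The set $\Gamma\cap B_{2s}(p)$ lies within $o(1)s$ of the axis. Every $2$-plane orthogonal to the axis at a point of $B_s(p)$ contains a point of $\Gamma\cap B_{2s}(p)$.
\end{enumerate}

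All but the last statement follow from Lemmas \ref{compact} and \ref{twophase}. For the last, take a triangle in the plane with one vertex in the middle of each wedge, at distance $s/2$ from the axis. The closed sets $E_1,E_2,E_3$ cover the triangle. The $i$th vertex lies in $E_i$, and the side joining vertices $i$ and $j$ lies in $E_i\cup E_j$. The Knaster--Kuratowski--Mazurkiewicz lemma gives a common point.

Fix a small dimensional constant $\lambda$. By (Y2), for small $\delta$ the set $\Gamma\cap B_s(p)$ is covered by $C\lambda^{2-n}\le\lambda^{3/2-n}$ balls of radius $\lambda s$ centered on $\Gamma$. Iteration and Lemma \ref{density} give
\begin{equation}\label{tube}
\Hh^{n-1}\big(M\cap B_{1/2}\cap\{\rho<t\}\big)\le Ct^{1/2}\qquad(0<t<1).
\end{equation}

\begin{lem}\label{compare}
Let $p\in\Gamma\cap B_2$ and $s\le1$, and let $\delta$ be small.
\begin{enumerate}
\item[(a)] If $q\in\Gamma$, $B_t(q)\subset B_s(p)$ and $t\ge s/8$, then
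\[
|\nu_i(p,s)-\nu_i(q,t)|\le C\big(\beta(p,s)+\beta(q,t)\big).
\]
\item[(b)] If $x\in M_i$ and $\rho(x)=|x-p|=s/2$, then $M$ is a graph in $B_{s/8}(x)$, and on this graph
\[
|\nu-\nu_i(p,s)|+s^{1/2}[\nu]_{C^{0,1/2}}\le C\big(\beta(p,s)+\Lambda s\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By (Y1), $M_i\cap B_t(q)$ contains a graph over a disc of radius $t/8$. This graph lies within $s\beta(p,s)$ of $H_i(p,s)$ and within $t\beta(q,t)$ of $H_i(q,t)$. This proves (a). In (b), property (Y2) shows that $x$ has distance at least $s/2-o(1)s$ from the axis. Hence Lemma \ref{twophase} applies in $B_{s/4}(x)$.
\end{proof}

The axis is a transversal intersection of two of the hyperplanes. So $\Gamma\cap B_s(p)$ lies within $Cs\beta(p,s)$ of it. For the same reason, two of our triods at a common point are as close in a unit ball as their normals, up to a constant factor. Define
\[
\bar\beta(p,r)=(\Lambda r)^{3/4}+\sup\{\beta(q,s):q\in\Gamma,\ B_s(q)\subset B_r(p)\}.
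\]

\begin{prop}[Excess Decay]\label{decay}
There is $C_1=C_1(n,N)$ with the following property. For every $\theta\in(0,1/100)$ there is $\delta>0$ such that every $\delta$-trapped partition satisfies
\[
\beta(0,\theta)\le C_1\theta\,\bar\beta(0,1).
\]
\end{prop}

\begin{proof}
Suppose that the estimate fails along a sequence with $\delta\to0$. We suppress the index and pass to subsequences freely. The constants $C$ below do not depend on $\theta$ or $C_1$. Put $h=\bar\beta(0,1)$. Then $0<h=o(1)$ and $\Lambda\le h^{4/3}$.

Write $x=(x',y)\in\R^2\times\R^{n-2}$ and $r=|x'|$. Rotate so that $Y(0,1)$ consists of the half-hyperplanes $H_i=\{(r\tau_i,y):r\ge0\}$, with unit vectors $\tau_i\in\R^2$ and normals $\nu_i\in\R^2$. In the limit the normals make angles $2\pi/3$ with each other and sum to zero.

\smallskip
\emph{Step 1: the sheets.} Apply Lemma \ref{compare}(a) along the chain of balls $B_1\supset B_{1/2}(p)\supset B_{1/4}(p)\supset\cdots$. We obtain
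\begin{equation}\label{log}
|p'|\le Ch,\qquad|\nu_i(p,s)-\nu_i|\le Ch\log(1/s)\qquad(p\in\Gamma\cap B_{1/2},\ s\le1/2).
\end{equation}
By Lemma \ref{compare}(b), it follows that $|\nu-\nu_i|\le Ch\log(1/\rho)$ on $M_i\cap B_{1/5}\setminus\Gamma$. Summing over dyadic values of $\rho$ with \eqref{tube} gives
\begin{equation}\label{noconc}
\int_{M_i\cap B_{1/5}\cap\{\rho<t\}}|\nu-\nu_i|\le Ch\,t^{1/4}\qquad(0<t<1/5).
\end{equation}
Also $|\rho-r|\le Ch$ in $B_{1/5}$, by \eqref{log} and (Y2).

Let $D=\{(r,y):0<r<1/10,\ |y|<1/10\}$, which we regard as a subset of each $H_i$. Let $K$ be a large constant. The part of $M_i\cap B_{1/5}$ that projects to $D\cap\{r>Kh\}$ lies within $h$ of $H_i$, and on it $|\nu-\nu_i|\le Ch\log(1/h)=o(1)$. So the projection is a proper local diffeomorphism, hence a covering. It has one sheet by (Y1). This part of $M_i$ is thus the graph of a function $u_i$, with
\[
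|u_i|\le h,\qquad|\nabla u_i|\le Ch\log(1/r).
\]
Let $U=\{r<1/10,\ |y|<1/10\}\subset\R^n$. The rest of $M_i\cap U$ lies in $\{r\le(K+1)h\}$, so its area is at most $Ch$ by Lemma \ref{density}. Consequently, for every $C^1$ function $\Psi(x,\nu)$ with compact support in $U\times\mathbb S^{n-1}$,
\begin{equation}\label{linear}
\Big|\int_{M_i}\Psi(x,\nu)-\int_{H_i}\Psi(x,\nu_i)\Big|\le Ch\|\Psi\|_{C^1}.
\end{equation}

\smallskip
\emph{Step 2: the blow-up.} By Lemma \ref{compare}(b) and \eqref{graph}, $u_i/h$ converges in $C^1_{\rm loc}(D)$ to a harmonic function $v_i$. It satisfies $|v_i|\le1$ and $|\nabla v_i|\le C\log(1/r)$. Thus $v_i\in W^{1,2}(D)$, and $v_i$ is continuous up to $\{r=0\}$.

Consider points $p\in\Gamma\cap B_{1/2}$ along the sequence whose last coordinates converge to some $y$ with $|y|<1/10$, and for which $p'/h$ converges to some $\kappa$. By (Y2) and \eqref{log}, such points exist for every $y$. Fix a small $s>0$. The point $x$ of the $i$th graph over $(s/2,y)$ lies in $B_s(p)$, so it is within $hs$ of $H_i(p,s)$. By \eqref{log}, $|(x-p)\cdot\nu_i|\le Chs\log(1/s)$. Divide by $h$, pass to the limit, and let $s\to0$. This gives
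\begin{equation}\label{trace}
v_i(0,y)=\kappa\cdot\nu_i\qquad(i=1,2,3).
\end{equation}
So $\kappa=\kappa(y)$ does not depend on the choice of the points. We have $\kappa(0)=0$ because $0\in\Gamma$, and $v_1+v_2+v_3=0$ on $\{r=0\}$.

\smallskip
\emph{Step 3: the balance of forces.} Let $a\in\R^2$ be a unit vector. Let $\zeta(y)$ be smooth and supported in $\{|y|<1/10\}$, with $\int\zeta=0$. Let $\chi(r)$ be smooth, equal to $1$ on $[0,1/20]$, and supported in $[0,1/10)$. Put $\phi=\chi\zeta$ and $X=\phi a$. In this step constants may depend on $\phi$.

On the unit sphere write $\mathsf B_i(\nu)=I-\nu\otimes\nu+\mathsf R_i(\nu)$, so that $\|\mathsf R_i\|_{C^1}\le C\delta$. Since $\mathsf R_i(\nu_i)\nu_i=0$, the divergence theorem on $H_i$ gives
\[
\int_{H_i}\mathsf R_i(\nu_i):DX=-\big(a\cdot\mathsf R_i(\nu_i)\tau_i\big)\int\zeta=0 .
\]
By \eqref{linear}, the corresponding integral over $M_i$ is $O(\delta h)$. Hence \eqref{first} yields
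\begin{equation}\label{areavar}
\sum_i\int_{M_i}\Div_MX=O(\Lambda+\delta h)=o(h),\qquad \Div_MX=a\cdot\nabla\phi-(a\cdot\nu)(\nu\cdot\nabla\phi).
\end{equation}

Fix $t<1/40$. On the part of $M_i\cap U$ that does not lie over $\{r>t\}$, we have $\chi=1$ and $\rho<3t$. Both $a$ and $\nu_i$ are orthogonal to $\nabla\zeta$, so $|\Div_MX|\le C|\nu-\nu_i|$ there. By \eqref{noconc}, this part contributes at most $Cht^{1/4}$.

Over $\{r>t\}$ we expand to first order in $u_i$. The function $\phi$ is even under reflection in the hyperplane containing $H_i$. Hence at the point of the graph over $z\in H_i$,
\[
\nabla\phi=\nabla\phi(z)+u_i\,\partial^2_{\nu_i}\phi(z)\,\nu_i+O(h^2),\qquad \nu_i\cdot\nabla\phi(z)=0 .
\]
Also $\nu=\nu_i-\nabla u_i+O(h^2)$, and the area element is $1+O(h^2)$, with errors depending on $t$. The terms with $\partial_{\nu_i}^2\phi$ cancel, and the integrand becomes
\[
(a\cdot\tau_i)\chi'\zeta+(a\cdot\nu_i)\nabla u_i\cdot\nabla\phi+O(h^2).
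\]
The first term integrates to zero in $y$. Divide \eqref{areavar} by $h$, pass to the limit, and let $t\to0$. We obtain
\begin{equation}\label{neumann}
\int_D\nabla w_a\cdot\nabla(\chi\zeta)=0,\qquad w_a=\sum_i(a\cdot\nu_i)v_i .
\end{equation}

\smallskip
\emph{Step 4: a better triod.} The function $w_a$ is harmonic and has finite energy. By \eqref{neumann}, its normal derivative on $\{r=0\}$ annihilates all test functions of mean zero. So this derivative is a constant $c_a$, and the gradient bound of Step 2 gives $|c_a|\le C$. Therefore $w_a-c_ar$ extends harmonically by even reflection. The sum $\sum v_j$ extends harmonically by odd reflection. Since
\[
v_i=\tfrac13\sum_jv_j+\tfrac23w_{\nu_i},
\]
each $v_i$ has $C^2$ norm at most $C$ on $\{r\le1/20,\ |y|\le1/20\}$. By \eqref{trace} the same is true of $\kappa$. Put $A=D\kappa(0)$ and $\alpha_i=\partial_rv_i(0)$. Then
\begin{equation}\label{taylor}
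|\kappa(y)-Ay|+|v_i(r,y)-\alpha_ir-(Ay)\cdot\nu_i|\le C\theta^2\qquad(r,|y|\le2\theta).
\end{equation}

Let $\tilde Y$ be the triod at $0$ with half-hyperplanes
\[
\tilde H_i=\big\{\big(r(\tau_i+h\alpha_i\nu_i)+hAy,\ y\big):r\ge0,\ y\in\R^{n-2}\big\}.
\]
We claim that every $x\in M_i\cap B_\theta$ satisfies
\begin{equation}\label{better}
\dist(x,\tilde H_i)\le Ch\theta^2+o(h).
\end{equation}
If $r(x)\ge2\theta^3$, this follows from \eqref{taylor} and the convergence $u_i/h\to v_i$.

If $r(x)<2\theta^3$, use (Y2) to choose $p\in\Gamma$ with the same $y$ coordinate as $x$. Put $s=3\theta^3$, so that $x\in B_s(p)$. Then $x$ is within $hs$ of $H_i(p,s)$. By \eqref{log}, it is within $Chs\log(1/s)\le Ch\theta^2$ of $p+\tilde H_i$. By Step 2 and \eqref{taylor}, $p$ is within $Ch\theta^2+o(h)$ of the axis of $\tilde Y$. Translations along this axis preserve $\tilde H_i$, so \eqref{better} follows.

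Thus $\beta(0,\theta)\le C\theta h+o(h)$. This is a contradiction if $C_1>C$.
\end{proof}

\begin{prop}\label{regular}
Let $\E$ be $\delta$-trapped with $\delta$ small. In $B_{1/200}$ the set $\Gamma$ is a graph over the axis of $Y(0,1)$. Each $M_i$ is a graph with boundary $\Gamma$ over a domain in the hyperplane containing $H_i(0,1)$. All of these graphs have $C^{1,1/2}$ norm $o(1)$.
\end{prop}

\begin{proof}
Fix $\theta<1/100$ such that $C_1\theta+\theta^{3/4}\le(\theta/2)^{1/2}$. Let $p\in\Gamma\cap B_1$ and $r\le1/2$. If $q\in\Gamma$ and $B_s(q)\subset B_{\theta r/2}(p)$, then $B_{s/\theta}(q)\subset B_r(p)$. Proposition \ref{decay}, applied to $\E_{q,s/\theta}$, gives $\beta(q,s)\le C_1\theta\bar\beta(p,r)$. Hence
\[
\bar\beta(p,\theta r/2)\le(\theta/2)^{1/2}\,\bar\beta(p,r).
\]
Iteration gives $\beta(p,s)+\Lambda s\le\omega s^{1/2}$ for $s\le1/2$, where $\omega=o(1)$.

By Lemma \ref{compare}(a), the normal $\nu_i(p,s)$ converges as $s\to0$, with error at most $C\omega s^{1/2}$. We use the limit to define $\nu$ on $\Gamma\subset M_i$. We claim that for $x,z\in M_i\cap\overline B_{1/100}$,
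\begin{equation}\label{whitney}
|\nu(x)-\nu(z)|\le C\omega|x-z|^{1/2},\qquad|(x-z)\cdot\nu(x)|\le C\omega|x-z|^{3/2}.
\end{equation}
If $|x-z|<\rho(x)/4$, this follows from Lemma \ref{compare}(b). Otherwise let $p\in\Gamma$ be a nearest point to $x$, and put $s=20|x-z|$. Both points lie within $\omega s^{3/2}$ of $H_i(p,s)$. By Lemma \ref{compare}, both normals lie within $C\omega s^{1/2}$ of $\nu_i(p,s)$. This proves \eqref{whitney}.

By Whitney's extension theorem, $M_i\cap\overline B_{1/100}$ lies on a graph $G_i$ over the stated hyperplane, with $C^{1,1/2}$ norm $o(1)$. The transversal intersection $G_1\cap G_2$ is a $C^{1,1/2}$ graph over the axis. It contains $\Gamma$, so it equals $\Gamma$ near the origin by (Y2). The set $M_i\setminus\Gamma$ is a relatively closed hypersurface in $G_i\setminus\Gamma$, so it is also open there. It is therefore a union of sides of $\Gamma$ in $G_i$. By (Y1) it consists of exactly one side.
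\end{proof}

\subsection{Proof of the $\ep$-regularity theorem and the volume bounds}

We now use the density barrier to pass from one scale to all smaller scales.

\begin{lem}\label{three}
A minimal cone with at least three phases has density at least $3/2$. Equality holds only for $Y$-cones.
\end{lem}

\begin{proof}
We use downward induction on the dimension of the spine $V$. If $\dim V\ge n-2$, the claim follows from (C1). Let $\dim V\le n-3$.

Suppose that some $x\notin V$ lies in three phases. A tangent cone at $x$ has at least three phases and a larger spine. So the density of the original cone is greater than $\Theta(x,0^+)\ge3/2$.

Otherwise the closed sets $E_i\cap E_j$ are pairwise disjoint outside $V$. Each of them is then stationary outside $V$. It is stationary across $V$ as well, by a cutoff argument, because $\dim V\le n-3$. At least two of these sets have positive measure, and each such set has density at least $1$ at the vertex. So the density of the cone is at least $2$.
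\end{proof}

\begin{lem}[Trapping]\label{trap}
Let $\E^m$ be $\ep_m$-admissible with $\ep_m\to0$. Suppose that $\E^m$ converges to a cone in $\Y$ and that $0\in\Gamma^m$. Then $\E^m$ is $\delta_m$-trapped for some $\delta_m\to0$.
\end{lem}

\begin{proof}
Points of $\Gamma^m\cap B_4$ accumulate only on the axis of the limit. So their densities at any fixed radius tend to $3/2$. We first note that the conclusion holds if
\begin{equation}\label{upper}
\limsup_{m\to\infty}\ \sup\{\Theta_m(p,s):p\in\Gamma^m\cap B_4,\ s\le1\}\le3/2 .
\end{equation}
Indeed, let $p_m\in\Gamma^m\cap B_4$ and $s_m\le1$. Any limit of $\E^m_{p_m,s_m}$ then has $\Theta(0,r)\le3/2$ for all $r$, and its phases $1,2,3$ contain the origin. Lemma \ref{three} gives $\Theta(0,0^+)\ge3/2$. So the limit is a cone of density $3/2$, and it belongs to $\Y$.

If the $\E^m$ are minimal partitions, then \eqref{upper} follows from monotonicity. So the lemma holds in that case.

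Next we show that for some $b_0>3/2$, no minimal cone with at least three phases has density in $(3/2,b_0)$. Otherwise there are such cones $\Cc^m$ with densities strictly decreasing to $3/2$. After relabeling the phases, a subsequence converges to a cone in $\Y$. By the case just treated, $\Cc^m$ is $\delta_m$-trapped with $\delta_m\to0$. By Proposition \ref{regular}, its vertex is a junction point for large $m$. Since $\Cc^m$ is a cone, its interface consists of three half-hyperplanes. Its density is then $3/2$, which is a contradiction.

In the general case, suppose that \eqref{upper} fails. Then Lemma \ref{barrier} applies to a subsequence of translates $\E^m_{p_m,1}$, with some $b\in(3/2,b_0)$. It produces a minimal cone of density $b$ with at least three phases, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Take $c_0=1/400$. Suppose that the theorem fails along a sequence $\E^m$ for which $\eta_0$ and $\ep$ tend to zero. A subsequence converges to one of the cones in (C1). If this cone has one or two phases, Lemmas \ref{compact} and \ref{twophase} give a contradiction.

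Otherwise we may assume that the limit lies in $\Y$. The argument for (Y2) gives points $p_m\in\Gamma^m$ with $p_m\to0$. Lemma \ref{trap} and Proposition \ref{regular} apply to $\E^m_{p_m,1}$ and again give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Cover $B_1$ by balls of radius $\ep/(1+\Lambda)$ and rescale. This reduces the theorem to the case of $\ep$-admissible partitions. We may also assume that $\eta\le\min(\eta_0,1/2)$ and that $r=2^{-J}$. Put $X_j=\Ss^{n-3}_{\eta,2^{-j}}$ for $j\ge0$, and $X_{-1}=B_1$.

Theorem \ref{epsreg} gives $S\cap B_1\subset X_J$. So the estimate for $S$ follows from Theorem \ref{volume}.

For $0\le j\le J$, Theorem \ref{volume} shows that $X_{j-1}\setminus X_j$ is covered by $C2^{j(n-3+\eta)}$ balls of radius $c_02^{-j}$ with centers in this set. At each center, $\E$ is $(\eta,s,n-2)$-symmetric for some $s\ge2^{-j}$. By Theorem \ref{epsreg}, the singular set in each of these balls lies on a $1$-Lipschitz graph of dimension $n-2$. Its $r$-neighborhood has volume at most $C2^{-j(n-2)}r^2$. Adding the contribution of $X_J$, we get
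\[
\Vol\big(T_r(\Sing\cap B_1)\big)\le Cr^{3-\eta}+Cr^2\sum_{j=0}^J2^{-j(1-\eta)}\le Cr^2 .
\]

Finally, blow up \eqref{first} at a junction point, with phases labeled $1,2,3$. The tangent triod has zero first variation. If $\tau_i$ and $\nu_i$ are its inner conormals and normals, this says that
\[
0=\sum_i\mathsf B_i(\nu_i)\tau_i=\sum_i\big(F_i(\nu_i)\tau_i-(\nabla F_i(\nu_i)\cdot\tau_i)\nu_i\big).
\]
The right side is the projection of $\sum\nabla F_i(\nu_i)$ to the normal plane of the junction, rotated by a right angle. This is Herring's condition.
\end{proof}

\subsection{Counting the remaining singular points}

We are now in the setting of Theorem \ref{count}. By (C2) and (C3), minimal cones have finitely many densities, and every $1$-symmetric minimal cone is $(n-2)$-symmetric. Put
\[
A_j(x)=\{z:2^{-j-1}<|z-x|\le2^{-j}\}.
\]

\begin{lem}\label{annulus}
There are $\xi,\ep>0$ with the following property. If $\E$ is $\ep$-admissible, $x\in B_1$, and $j\ge0$ is not $\xi$-bad at $x$, then $S\cap A_j(x)=\emptyset$.
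\end{lem}

\begin{proof}
Otherwise, after rescaling, there are $\ep_m$-admissible partitions $\E^m$ with $\ep_m\to0$ that converge to a minimal cone $\Cc$, and there are points $z_m\in S^m$ with $z_m\to z\ne0$. Tangent cones of $\Cc$ at $z$ are $1$-symmetric, hence $(n-2)$-symmetric. So $\Cc$ is $(\eta_0/2,s,n-2)$-symmetric at $z$ for some $s\in(0,1)$. For large $m$, $\E^m$ is then $(\eta_0,s,n-2)$-symmetric at $z_m$. This contradicts Theorem \ref{epsreg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
As before, we may assume that $\E$ is $\ep$-admissible, and it is enough to count the points of $S\cap B_{1/2}$. Apply Lemma \ref{bad} with $\sigma=0$, together with Lemma \ref{annulus}. For each $x\in B_1$, at most $Q$ of the annuli $A_j(x)$ meet $S$.

Let $X\subset B_{1/2}$ be a finite set such that, for each $x\in X$, at most $Q$ of the annuli $A_j(x)$ meet $X$. We show by induction on $Q$ that $\#X\le C_2^Q$, where $C_2$ depends only on $n$. If $Q=0$, then $X$ has at most one point. Otherwise let $\Delta>0$ be the diameter of $X$, and divide $X$ into at most $C_2$ subsets of diameter at most $\Delta/4$. For each $x\in X$ there is a point of $X$ at distance at least $\Delta/2$ from $x$. The annulus about $x$ that contains this point does not meet the subset containing $x$. So each subset satisfies the hypothesis with $Q-1$ in place of $Q$. This completes the induction. Applying the result to all finite subsets of $S\cap B_{1/2}$ proves the bound.

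Now let $n=3$ and $x\in S$. We may assume that $\xi\le\eta_0$. For all large $j$, the partition $\E_{x,2^{-j}}$ is within distance $\xi$ of a minimal cone. By Theorem \ref{epsreg} and (C2), this cone is tetrahedral.

Apply Lemma \ref{trap} and Proposition \ref{regular} along the edges of the cone, and Lemma \ref{twophase} along its faces. They show that, if $\xi$ and $\ep$ are small, then near $\overline{A_j(x)}$ the interface consists of six sheets and four junction curves that are $C^1$ close to those of the cone. In particular they are transversal to the spheres about $x$, and exactly four phases are present. The descriptions in consecutive annuli agree on their common sphere. This proves the last assertion.
\end{proof}

\end{document}
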